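\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}_0}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dil}{\mathsf{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fin}{\hfill $\blacksquare$\medskip}

\title{First integrals for the cubic wave equation:\\ infinite time and optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\emph{For the defocusing cubic wave and Klein--Gordon equations on $\R^{1+3}$, we extend H\'elein's first integrals to unbounded time intervals, to the Sobolev exponent $s=1/2$ and, by resummation, to large solutions. For the wave equation we show that this exponent is optimal from both sides. If $s<1/2$, a continuum of solutions may have the same Cauchy data. If $s>1/2$, a continuum of finite energy solutions may scatter to the same free wave. In particular the wave operators are not well defined on the energy space.}
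\end{abstract}

We study real solutions on $\R^{1+3}$ of
\begin{equation}\label{nlw}
 \square u+m^2u+u^3=0,\qquad \square=\partial_t^2-\Delta,\quad m\geq0.
\end{equation}
Set $\omega=\sqrt{m^2-\Delta}$ and let $\E^s$ be the space of \emph{free waves} (solutions of $\square\varphi+m^2\varphi=0$) such that $\omega^s\varphi(0)$ and $\omega^{s-1}\partial_t\varphi(0)$ are in $L^2$. Let $\Theta_tu$ be the free wave which has the Cauchy data $[u]_t=(u(t),\partial_tu(t))$ at time $t$, and let $V_t(\varphi)$ be the one which has the data $(0,\varphi(t)^3)$. In \cite{helein} F.~H\'elein wrote (\ref{nlw}), together with a large class of dispersive equations, in the form $\frac{d}{dt}\Theta_tu+V_t(\Theta_tu)=0$. He let $V_t$ act as a derivation on analytic functionals $f$ of a free wave and formed the chronological exponential
\begin{equation}\label{texp}
 U_{t_1}^{t_2}f=\sum_{k=0}^\infty U^{[k]}f,\qquad
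 U^{[k]}f=\int_{t_1<\tau_1<\cdots<\tau_k<t_2}V_{\tau_k}\cdots V_{\tau_1}\cdot f\ d\tau_1\cdots d\tau_k.
\end{equation}
His main theorem says that this series converges and is a first integral:
\begin{equation}\label{first}
 (U_{t_1}^{t_2}f)(\Theta_{t_2}u)=f(\Theta_{t_1}u).
\end{equation}
It requires $t_2-t_1$ to be small in terms of the size of $u$ and, for (\ref{nlw}), it is stated for $s>3/2$ or $s=1$. He asked whether (\ref{first}) persists for infinite times, with $\Theta_{\pm\infty}u=u_\pm:=\lim_{t\to\pm\infty}\Theta_tu$, so that the wave operators $W_\pm:u_\pm\mapsto\Theta_0u$ would be well defined and analytic. He expected this to be the case for $m=0$ and $s=1$.

Our first result removes the restriction on time and lowers the regularity. Below $\F_r$ is the space of power series on $\X$ which converge absolutely at radius $r$ (see Section~\ref{sec-not}). The terms of (\ref{texp}) are defined by continuity for rough data, and as improper integrals for infinite times.

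\begin{theo}\label{theoA}
Let $m\geq0$, let $\X$ be $\E^{1/2}$ or $\E^{1/2}\cap\E^1$, and let $J=(t_1,t_2)$, where $-\infty\leq t_1<t_2\leq+\infty$.
\begin{enumerate}
\item[(i)] There is $r_0>0$, independent of $J$, such that for $0<r\leq r_0$ the series (\ref{texp}) defines an operator of norm at most $1$ from $\F_{2r}$ to $\F_r$. Identity (\ref{first}) holds for all $f\in\F_{2r}$ and all solutions $u\in L^4(J\times\R^3)$ with $\|\Theta_{t_2}u\|_\X\leq r$.
\item[(ii)] Let $\psi\in\X$ be of any size. Assume that for each $\lambda\in[0,1]$ the equation $\square u+m^2u+\lambda u^3=0$ has a solution $u_\lambda\in L^4(J\times\R^3)$ with $\Theta_{t_2}u_\lambda=\psi$. Then for all $f\in\bigcap_{r>0}\F_r$,
\begin{equation}\label{ML}
 f(\Theta_{t_1}u_1)=\lim_{\alpha\downarrow0}\sum_{k=0}^\infty\frac{(U^{[k]}f)(\psi)}{\Gamma(1+\alpha k)}.
\end{equation}
\end{enumerate}
\end{theo}

If $m>0$, then $\E^{1/2}\cap\E^1=\E^1$ and (ii) applies to every finite energy solution on every interval (Section~\ref{sec-ex}). If $m=0$, the theorem does not cover the energy space $\E^1$. Our main result is that no formula, convergent or resummed, can do so, because a solution is not determined by its asymptotic state.

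\begin{theo}\label{theoB}
Let $m=0$ and $1/2<s\leq1$. For every $\psi$ in a dense subset of $\E^s\cap\E^1$, there is a continuum of distinct global finite energy solutions $u$ of (\ref{nlw}) such that $\|u(t)\|_{L^6}=O(t^{-1/2})$ and
\[
 \Theta_tu\longrightarrow\psi\quad\hbox{in }\E^s\cap\E^1\quad\hbox{as }t\to+\infty.
\]
\end{theo}

Thus there is no non-empty open subset of $\E^1$ on which $\Theta_0u$ is a function of $u_+$, and the same holds for $u_-$ by time reversal. This disproves the expectation in \cite{helein}. It does so even among solutions with $\int_0^\infty\|u(t)\|_{L^6}^3dt<\infty$, which is the type of bound on which that expectation was based.

Below the exponent $1/2$ the same obstruction appears in finite time.

\begin{theo}\label{theoC}
Let $m=0$ and $1/4\leq s<1/2$. For every $\psi$ in a dense subset of $\E^s$, there are $T>0$ and a continuum of distinct solutions $u$ of (\ref{nlw}) on $[0,T]\times\R^3$ such that $\|u(t)\|_{L^4}=O(t^{-1/4})$,
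\[
 [t\mapsto\Theta_tu]\in C^0([0,T],\E^s)\quad\hbox{and}\quad\Theta_0u=\psi.
\]
The data $[\psi]_0$ are compactly supported and smooth outside the origin.
\end{theo}

The solutions we construct do not depend on $s$. Hence uniqueness for the Cauchy problem fails in $C^0([0,T],H^s\times H^{s-1})$ for every $s<1/2$, with $u^3\in L^1([0,T],L^{4/3})$.\\

\noindent\textbf{Plan of the paper}

Section~\ref{sec-not} fixes the notations and Section~\ref{sec-pos} proves Theorem~\ref{theoA}. The other two theorems come from one construction. In Section~\ref{sec-beams} we show that rapidly oscillating self-similar beams act on slower waves as a nonnegative potential. Section~\ref{sec-lin} gives a Floquet theory for such potentials, in which dilations replace time translations. In Section~\ref{sec-cav} we arrange many beams so that they form the wall of an expanding cavity, and we use one more beam to excite a parametric resonance inside it. In Section~\ref{sec-main} we obtain an exact, discretely self-similar, unstable solution of (\ref{nlw}) and we deduce Theorems~\ref{theoB} and \ref{theoC}. Section~\ref{sec-ex} illustrates Theorem~\ref{theoA}.\\

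\noindent\textbf{Further comments}

Theorem~\ref{theoA} is the part closest to known results. The small data theory at $s=1/2$ is due to H.~Lindblad and C.~Sogge \cite{ls}. Analyticity of wave and scattering operators was proved for the massive equation by J.~Baez and Z.~Zhou \cite{bz}, and by R.~Carles and I.~Gallagher \cite{cg} in a general setting based on Strichartz estimates. We apply the same type of argument to the coupling constant, identify the Taylor series with (\ref{texp}), and use Mittag-Leffler's summation, a classical device for ordinary differential equations.

We know of no earlier result like Theorem~\ref{theoB} for (\ref{nlw}). Concerning Theorem~\ref{theoC}, ill-posedness below the scaling exponent is well known in the sense of a lack of continuous dependence \cite{cct}. Recently P.~Qu and M.~Zhang \cite{qz} proved non-uniqueness for semilinear wave equations in a class of singular weak solutions, where the nonlinear products have to be defined in negative Sobolev spaces. Our solutions are functions, satisfy Duhamel's formula, and have every Sobolev regularity below the critical one.

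Several ideas are borrowed. That an unstable self-similar solution produces non-uniqueness is the scenario of H.~Jia and V.~\v Sver\'ak \cite{js}, carried out for fluids with an external force in \cite{vishik,abc}. Parametric resonance behind a high barrier was used by F.~Colombini, V.~Petkov and J.~Rauch \cite{cpr} for linear waves with a prescribed positive time-periodic potential. Time-weighted Lebesgue spaces are a standard tool for small self-similar waves \cite{pecher}, and the mean effect of fast oscillations is familiar from nonlinear geometric optics and from relativity \cite{burnett}. Our task is to make the unforced equation generate the barrier and the excitation by itself.

We do not decide whether, for $m=0$, \emph{every} finite energy solution scatters in $\E^1$ (see \cite{shen} for partial results). Nor do we describe the solutions of Theorem~\ref{theoB} as $t\to-\infty$. So that theorem is about $W_\pm$, and not about the map $u_-\mapsto u_+$.

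\section{Notations and classical tools}\label{sec-not}

\textbf{Generalities} --- We write $X=(t,x)$, $|X|$ for its Euclidean norm, and $X\cdot X'=tt'-x\cdot x'$. The norm of $L^q(\R^3)$ is $\|\cdot\|_q$. We set $G(t)=\omega^{-1}\sin t\omega$. Solutions are always understood to satisfy Duhamel's formula. We use the Sobolev embeddings, often in the dual form
\begin{equation}\label{sob}
 L^q(\R^3)\subset\dot H^{s-1}(\R^3),\qquad 3/q=5/2-s,\quad -1/2<s\leq1.
\end{equation}
For $m=0$, finite energy means $[u]_t\in(\dot H^1\cap L^4)\times L^2$. Such data give rise to a unique global finite energy solution, and its energy is conserved \cite{gv}.\\

\noindent\textbf{Power series} --- As in \cite{helein}, $\F_r$ is the Banach space of series $f=\sum_df^{(d)}$ of homogeneous polynomials on $\X$, with norm $\sum_d\|f^{(d)}\|_\otimes r^d$. Here $\|\cdot\|_\otimes$ is the norm of the associated symmetric multilinear map.\\

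\noindent\textbf{Linear estimates} --- Strichartz' inequalities \cite{str77,ls} state that, if $\square u+m^2u=F$ on $J\times\R^3$ and $t_0\in\overline J\subset[-\infty,+\infty]$, then
\begin{equation}\label{strich}
 \|u\|_{L^4(J\times\R^3)}+\sup_{t\in J}\|\Theta_tu\|_{\E^{1/2}}\leq C\|\Theta_{t_0}u\|_{\E^{1/2}}+C\|F\|_{L^{4/3}(J\times\R^3)}.
\end{equation}
If $m=0$ and $t>0$, then $G(t)$ is the convolution with a positive measure of mass $t$ carried by $\{|x|=t\}$, and
\begin{equation}\label{disp}
 \|G(t)F\|_6\leq C\|F\|_2,\qquad \|G(t)F\|_4\leq Ct^{-1/2}\|F\|_{4/3},\qquad\|G(t)F\|_{12}\leq Ct^{1/2}\|F\|_4.
\end{equation}
The first bound is Sobolev's inequality and the second is in \cite{str70}. The third follows by interpolating the first with the bound on $L^\infty$.\\

\noindent\textbf{Singular points} --- Let $K(\zeta)$ be a holomorphic family of compact operators on a connected open set, with $1+K(\zeta)$ invertible somewhere. We call $\zeta$ \emph{singular} if $1+K(\zeta)$ is not invertible. By the analytic Fredholm theorem, singular points are isolated. They are also \emph{stable}: if holomorphic compact families $K_n$ converge to $K$ in norm, locally uniformly, then each neighbourhood of a singular point $\zeta_0$ of $K$ contains a singular point of $K_n$ for large $n$. Indeed the $(1+K_n)^{-1}$ are uniformly bounded on a small circle around $\zeta_0$. If they existed on the whole disc along a subsequence, they would be bounded at $\zeta_0$ by the maximum principle, and $1+K(\zeta_0)$ would be invertible.

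\section{The chronological exponential on an arbitrary interval}\label{sec-pos}

\emph{Proof of Theorem \ref{theoA}} --- Let $\mathcal S=L^4(J\times\R^3)$ if $\X=\E^{1/2}$, and $\mathcal S=\{u;\ u,\omega^{1/2}u\in L^4(J\times\R^3)\}$ otherwise. The equation with coupling constant $\lambda$ and $\Theta_{t_2}u=\psi$ reads
\begin{equation}\label{duh}
 u=\psi+\lambda\mathcal N(u,u,u),\qquad\mathcal N(u,v,w)(t)=\int_t^{t_2}G(t-t')(uvw)(t')\,dt'.
\end{equation}
By (\ref{strich}) and the fractional Leibniz rule, the inclusion $\X\subset\mathcal S$ and the trilinear maps $\mathcal N:\mathcal S^3\to\mathcal S$ and $\Theta_{t_1}\mathcal N:\mathcal S^3\to\X$ are bounded by a constant $C$ independent of $J$.

For a given function, $J$ can be cut into finitely many intervals on which its space-time norm is small. Working on these successively from $t_2$ gives three standard facts, also for complex $\lambda$ and $u$. First, (\ref{duh}) has at most one solution in $L^4$. Second, this solution is in $\mathcal S$ if $\psi\in\X$: on each interval the Picard iterates converge in $L^4$ and stay bounded in $\mathcal S$, since $\|\mathcal N(u,u,u)\|_{\mathcal S}\leq C\|u\|_{L^4}^2\|u\|_{\mathcal S}$. Third, $1-3\lambda\mathcal N(u,u,\cdot)$ is invertible on $\mathcal S$.

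\emph{Step 1: Majorants} --- Solve (\ref{duh}) in powers of $\lambda$. The coefficient of $\lambda^k$ is homogeneous of degree $2k+1$ in $\psi$. By induction, its multilinear norm is at most the coefficient of $z^{2k+1}$ in the analytic solution of $y=Cz+Cy^3$, $y(0)=0$. Hence $\Psi_\lambda(\psi):=\Theta_{t_1}u_\lambda$ is majorized, for $|\lambda|\leq1$, by $z+Cy(z)^3$. This is at most $2z$ for $0\leq z\leq r_0$, if $r_0$ is small. Therefore, for $f\in\F_{2r}$,
\begin{equation}\label{comp}
 f\circ\Psi_\lambda=\sum_k\lambda^kf_k,\qquad\sum_k\|f_k\|_{\F_r}\leq\|f\|_{\F_{2r}}.
\end{equation}

\emph{Step 2: $f_k=U^{[k]}f$} --- Assume first that $f$ is a polynomial, $J$ is bounded and $\psi\in\E^{1/2}\cap\E^1$. On this space $V_t$ is a continuous cubic vector field, by Sobolev's embeddings. For small $\lambda$, $\varphi(t)=\Theta_tu_\lambda$ solves $\varphi'+\lambda V_t(\varphi)=0$, so
\[
 f(\varphi(t))=f(\psi)+\lambda\int_t^{t_2}(V_\tau\cdot f)(\varphi(\tau))\,d\tau.
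\]
Iterating, $f(\varphi(t_1))=\sum_{k\leq n}\lambda^k(U^{[k]}f)(\psi)+O(\lambda^{n+1})$, which proves the claim in this case. Now $f_k$ is continuous on $\X$. It is also obtained from finitely many applications of $\mathcal N$, so $f_k(\psi)$ passes to the limit when $J$ increases to an unbounded interval. Hence $f_k$ is the extension of $U^{[k]}f$ announced in the introduction. Series $f$ are treated term by term, thanks to (\ref{comp}). This proves (i).

\emph{Step 3: Large data} --- Under the hypothesis of (ii), the implicit function theorem and uniqueness extend $\lambda\mapsto u_\lambda\in\mathcal S$ holomorphically to a complex neighbourhood of $[0,1]$. So $\phi(\lambda)=f(\Theta_{t_1}u_\lambda)$ is holomorphic there, and its Taylor coefficients at $0$ are $c_k=(U^{[k]}f)(\psi)$. For any function holomorphic near $[0,1]$, Mittag-Leffler's theorem \cite[\S4.11 and \S8.10]{hardy} gives $\sum_kc_k/\Gamma(1+\alpha k)\to\phi(1)$ as $\alpha\downarrow0$. This is (\ref{ML}).\fin

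\section{Beams and their potentials}\label{sec-beams}

From here until Section~\ref{sec-ex}, $m=0$ and we work on the half-space $t>0$. Let $\mathcal C=\{t>|x|\}$ and let $\Hy=\{y\in\mathcal C;\ y\cdot y=1\}$ be the hyperbolic space.

Fix a vector $\nu$ with $\nu\cdot\nu=-1$ whose time component $\nu^0$ is \emph{negative}. Let $\Hy_\nu$ be the hyperbolic plane $\{\eta\in\Hy;\ \eta\cdot\nu=0\}$. The formula
\[
 X=\tau\nu+q(\eta-\nu),\qquad\tau\in\R,\quad q>0,\quad\eta\in\Hy_\nu,
\]
defines coordinates on an open set containing $\mathcal C$. We have $X\cdot X=\tau(2q-\tau)$, so $\tau>0$ on $\mathcal C$. A \emph{beam} is a pair $(\tau,b)$, where
\[
 b=q^{-1}a(\eta)\,1_{\tau>0},\qquad a\in C_c^\infty(\Hy_\nu,\R),
\]
and $b$ is extended by zero. The functions $\tau$ and $b$ are homogeneous of degrees $1$ and $-1$.

\begin{lemm}\label{lem-beam}
(i) On the support of $b$ we have $|t-|x||\leq C\tau\leq C'|X|$. If $f$ is bounded and measurable, then $\square(f(\tau)b)=-f(\tau)1_{\tau>0}\,q^{-3}\Delta_{\Hy_\nu}a$ in the sense of distributions, and
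\[
 |f(\tau)b|\leq C\|f\|_\infty|X|^{-1},\qquad|\square(f(\tau)b)|\leq C\|f\|_\infty|X|^{-3}.
\]
(ii) Let $B\subset\Hy$ be an open geodesic ball and $y\in\Hy\setminus\overline B$. There is a beam with $b(y)\neq0$ and $b=0$ on $\overline B$.
\end{lemm}
\emph{Proof} --- (i) Consider the set where $t\geq0$, $\tau\geq0$ and $\eta\in\operatorname{supp}a$. There $0\leq t=\tau\nu^0+q(\eta^0-\nu^0)$, so $\tau\leq Cq$ and $q$ is comparable to $|X|$. In particular this set is closed in $\{t\geq0\}\setminus\{0\}$, so the extension by zero creates no singularity. Also $|t-|x||=|X\cdot X|/(t+|x|)\leq C\tau$. In a Lorentz frame where $\nu=(0,-1,0,0)$ we have $\tau=q-x^1$ and
\[
 \square=q^{-1}(\partial_q^2-\partial_{x^1}^2)\,q-q^{-2}\Delta_{\Hy_\nu}.
\]
The identity and the bounds follow.

(ii) The geodesic through $y$ orthogonal to the radius of $B$ misses $\overline B$. The time coordinate is not constant along it, so at some point $\eta$ it has a unit tangent vector $\nu$ with $\nu^0<0$. This geodesic is the fibre over $\eta$ of the projection $\Hy\to\Hy_\nu$ given by our coordinates. So $\eta$ is not in the projection of $\overline B$, which is compact. Choose $a$ vanishing on that set, with $a(\eta)=1$.\fin

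\begin{defi}
Let $\mu>0$ and $\Lambda=e^{2\pi/\mu}$. An \textbf{admissible potential} is a finite sum $Q=\sum_jw_j(\log\tau_j)\,b_j^2$, where the $(\tau_j,b_j)$ are beams and the $w_j$ are smooth, positive and $2\pi/\mu$-periodic.
\end{defi}
Such a potential satisfies $0\leq Q\leq C|X|^{-2}$ and $\Lambda^2Q(\Lambda X)=Q(X)$.

\begin{lemm}\label{lem-osc}
Let $Q$ be admissible. There is a sequence $(g_n)$ of functions of the form
\begin{equation}\label{g}
 g=\sum_j\sqrt{\tfrac23w_j(\log\tau_j)}\,\cos(k_j\mu\log\tau_j)\,b_j,\qquad k_j\in\mathbb N,
\end{equation}
such that $3g_n^2\to Q$ and $\square g_n+g_n^3\to0$ in the sense of distributions. They satisfy $\Lambda g_n(\Lambda X)=g_n(X)$ and, uniformly in $n$, $|g_n|\leq C|X|^{-1}$ and $|\square g_n|\leq C|X|^{-3}$.
\end{lemm}
\emph{Proof} --- The invariance is clear and the bounds come from Lemma~\ref{lem-beam}. By the Riemann--Lebesgue lemma, the first three powers of $\cos(k\mu\log\tau_j)$ tend weakly-$*$ to $0$, $1/2$ and $0$ as $k\to\infty$. Let the $k_j$ tend to infinity one after the other. The iterated weak-$*$ limit in $L^\infty$ of $(3|X|^2g^2,\,|X|^3g^3,\,|X|^3\square g)$ is then $(|X|^2Q,0,0)$. The weak-$*$ topology is metrizable on bounded sets, so this limit is reached along a sequence.\fin

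\section{The linear equation with a self-similar potential}\label{sec-lin}

We treat two cases together. The case $+$ will give Theorem~\ref{theoB} and the case $-$ Theorem~\ref{theoC}:
\[
\begin{array}{llll}
 (+)\quad & p=6,\quad & I=[1,+\infty),\quad & \displaystyle E^+F(t)=\int_t^\infty G(t'-t)F(t')\,dt';\\[3mm]
 (-) & p=4, & I=(0,\Lambda), & \displaystyle E^-F(t)=\int_0^tG(t-t')F(t')\,dt'.
\end{array}
\]
We write $E$ for $E^\pm$, so that $\square EF=F$. For $\delta\geq0$, let $\Y_\delta$ and $\ZZ_\delta$ be the spaces of measurable functions on $\{t>0\}$ with norms
\[
 \|z\|_{\Y_\delta}=\operatorname*{ess\,sup}_{t>0}\,t^{1-3/p\pm\delta}\|z(t)\|_p,\qquad
 \|F\|_{\ZZ_\delta}=\operatorname*{ess\,sup}_{t>0}\,t^{3-9/p\pm\delta}\|F(t)\|_{p/3}.
\]
They are complexified for spectral arguments. Note that $|X|^{-1}\in\Y_0$. By (\ref{disp}) and H\"older's inequality,
\begin{equation}\label{tri}
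 \|EF\|_{\Y_\delta}\leq C\|F\|_{\ZZ_\delta},\qquad\|z_1z_2z_3\|_{\ZZ_\delta}\leq\|z_1\|_{\Y_0}\|z_2\|_{\Y_0}\|z_3\|_{\Y_\delta}.
\end{equation}
The values of $EF$ for $t\in I$ depend only on those of $F$ for $t\in I$. Hence $E$ and the multiplication operators also act on the spaces $\Y_\delta(I)$, $\ZZ_\delta(I)$ of restrictions to $I$, and all bounds on their products remain valid there. Moreover $\Y_\delta(I)\subset\Y_0(I)$. Finally, the dilation $\dil z(X)=\Lambda^{\pm1}z(\Lambda^{\pm1}X)$ satisfies $\|\dil z\|_{\Y_\delta}=\Lambda^{-\delta}\|z\|_{\Y_\delta}$.

Given an admissible $Q$ and the sequence of Lemma~\ref{lem-osc}, we set
\[
 Kz=E(Qz),\qquad L=1+K,\qquad D_nz=E\big((3g_n^2-Q)z\big).
\]
These operators commute with $\dil$ and are bounded on $\Y_\delta$, uniformly in $n$.

\subsection{Compactness}

\begin{lemm}\label{lem-comp}
Assume that $|F_n|\leq|X|^{-2}|z_n|$, where $(z_n)$ is bounded in $\Y_\delta$. Then for every compact interval $J\subset(0,\infty)$ the sequence $(EF_n)$ is relatively compact in $C^0(J,L^p)$. It tends to $0$ in that space if $F_n\to0$ in the sense of distributions.
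\end{lemm}
\emph{Proof} --- Let $\chi_N$ be the indicator function of $\{1/N\leq t\leq N,\ |x|\leq N\}$. By (\ref{disp}),
\[
 \|E((1-\chi_N)F_n)(t)\|_p\leq C\int|t-t'|^{1-6/p}\,\big\|\big((1-\chi_N)|X|^{-2}\big)(t')\big\|_{p/2}\ t'^{\,3/p-1\mp\delta}\,dt',
\]
where the integral is over $(t,\infty)$ or $(0,t)$ respectively. This tends to $0$ as $N\to\infty$, uniformly in $n$ and $t\in J$. So we may replace $F_n$ by $\chi_NF_n$, which is bounded in $L^\infty_tL^4_x$ and has a fixed compact support.

For $t\in J$, $E(\chi_NF_n)(t)$ is supported in a fixed ball. It is bounded in $H^1\cap L^{12}$ and its time derivative is bounded in $L^2$, by the energy inequality and (\ref{disp}). The theorems of Rellich and Ascoli give compactness in $C^0(J,L^2)$, hence in $C^0(J,L^p)$ by interpolation. If $F_n\to0$, then $\chi_NF_n\to0$ weakly in $L^2$, so $0$ is the only limit point.\fin

\begin{lemm}\label{lem-D}
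As $n\to\infty$, $E(\square g_n+g_n^3)\to0$ in $\Y_0$. Moreover $D_nK$ and $D_n^2$ tend to $0$ in operator norm on $\Y_\delta$, for each $\delta\geq0$.
\end{lemm}
\emph{Proof} --- The first function is invariant under $\dil$, so it is enough to apply Lemma~\ref{lem-comp} with $J=[1,\Lambda]$. For the second claim, let $(z_n)$ be bounded in $\Y_\delta$ and let $y_n$ be $Kz_n$ or $D_nz_n$. We may replace each $z_n$ by its image under any power of the isometry $\Lambda^\delta\dil$, so it is enough to show that $D_ny_n\to0$ in $C^0([1,\Lambda],L^p)$. By Lemma~\ref{lem-comp}, $(y_n)$ is relatively compact in $L^1_{loc}$. Hence $(3g_n^2-Q)y_n\to0$ in the sense of distributions, and the same lemma concludes.\fin

\subsection{Floquet theory}

Let $\mathcal B=L^\infty([1,\Lambda),L^p)$. We identify a function $z$ with the sequence of the restrictions $z_k\in\mathcal B$ of $\dil^kz$, $k\in\Z$. The norm of $\Y_\delta$ is then equivalent to $\sup_k\Lambda^{k\delta}\|z_k\|$, and $I$ corresponds to $k\geq0$. Since $K$ commutes with $\dil$,
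\[
 (Kz)_k=\sum_{j\geq0}K_jz_{k+j}.
\]
The operators $K_j$ are compact on $\mathcal B$ by Lemma~\ref{lem-comp}, and $\|K_j\|\leq C\Lambda^{-j/4}$ by (\ref{disp}). So $\widehat K(\zeta)=\sum_j\zeta^jK_j$ is compact and holomorphic for $|\zeta|<\Lambda^{1/4}$. Moreover $1+\widehat K(0)$ is invertible, because $K_0$ is a Volterra operator with kernel $O(|t-t'|^{-1/2})$. Hence $\widehat K$ has finitely many singular points in the closed unit disc. For $|\zeta|=\Lambda^{-\delta}$, the operator $1+\widehat K(\zeta)$ is the restriction of $L$ to
\[
 \PP_\zeta=\{z\in\Y_\delta;\ \dil z=\zeta z\}\simeq\mathcal B.
\]

\begin{lemm}\label{lem-floq}
Assume that $\widehat K$ has no singular point on the circle $|\zeta|=\Lambda^{-\delta}$ and has one inside it. Then on the real space $\Y_\delta(I)$, $L$ has a bounded right inverse and a non-trivial kernel.
\end{lemm}
\emph{Proof} --- Let $\sum_{j\in\Z}\zeta^jM_j$ be the Laurent series of $(1+\widehat K(\zeta))^{-1}$ near the circle. Then $\sum_j\Lambda^{-j\delta}\|M_j\|<\infty$, and $(Mz)_k=\sum_jM_jz_{k+j}$ defines the inverse of $L$ on $\Y_\delta$. It is real since $L$ is. Extending by zero, applying $M$ and restricting to $I$ gives a right inverse on $\Y_\delta(I)$.

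If $\zeta$ is a singular point inside the circle, then $\zeta\neq0$ and $Lh=0$ for some non-zero $h\in\PP_\zeta$. The real and imaginary parts of $h|_I$ are in $\Y_\delta(I)$ and do not both vanish.\fin

\section{A resonant cavity}\label{sec-cav}

This section is devoted to the following result.

\begin{prop}\label{prop-unst}
In each of the cases $\pm$ there exist $\mu>0$, an admissible potential $Q$ and $\delta\in(0,1/6)$ with the following properties. The operator $L$ is invertible on $\PP_1$. On $\Y_\delta(I)$ it has a bounded right inverse and a non-trivial kernel.
\end{prop}

In $\mathcal C$ we write $X=\rho y$, with $\rho=e^\sigma$ and $y\in\Hy$. Then $dX=\rho^4d\sigma\,dy$ and
\[
 \square+Q=\rho^{-3}\big(\partial_\sigma^2+H+\widetilde Q\big)\rho,\qquad H=-\Delta_\Hy-1\geq0,\qquad\widetilde Q=\rho^2Q.
\]
Let $\T=\R/\frac{2\pi}\mu\Z$ and $\mathcal L=L^2(\T\times\Hy)$. The function $\widetilde Q$ is defined on $\T\times\Hy$ and is $O(|y|^{-2})$. Multiplication by such a function is compact from $H^1(\T\times\Hy)$ to $\mathcal L$.

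For $\re\gamma>0$, let $R(\gamma)=((\partial_\sigma-\gamma)^2+H)^{-1}$ on $\mathcal L$. On the Fourier mode $e^{ik\mu\sigma}$ it acts as $(\gamma_k^2+H)^{-1}$, where $\gamma_k=\gamma-ik\mu$. For $\xi\geq0$,
\begin{equation}\label{res}
 |\gamma_k^2+\xi^2|=|\gamma_k+i\xi|\,|\gamma_k-i\xi|\geq\re\gamma\cdot\max(|\gamma_k|,\xi).
\end{equation}
So $R(\gamma)$ is holomorphic in $\gamma$ and bounded from $\mathcal L$ to $H^1(\T\times\Hy)$. The same bound holds if we add to $H$ a bounded nonnegative function of $y$, or impose a Dirichlet condition.

\subsection{Parametric resonance in the hyperbolic space}

\begin{lemm}\label{lem-hyp}
There exist $\mu>0$, an admissible $Q$ and $\gamma$ with $\re\gamma>0$ such that $1+\widetilde QR(\gamma)$ is not invertible on $\mathcal L$.
\end{lemm}
\emph{Proof} --- Fix an open geodesic ball $B\subset\Hy$ and a beam $(\tau_0,b_0)$ such that $A_0=b_0^2|_\Hy$ does not vanish identically on $B$.

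\emph{Step 1: Choice of the frequency} --- For $\kappa\in\R$, consider $H+\kappa A_0$ on $B$ with the Dirichlet condition. By Rellich's theorem \cite[VII.3]{kato} its eigenvalues can be listed as real analytic functions $\ell_j(\kappa)$ on $\R$. The lowest eigenvalue is always simple, so it is one of these functions, say $\ell_1$. Its positive normalized eigenfunction $v_\kappa$ is analytic in $\kappa$. The function $\ell_1$ is strictly increasing, positive at $0$, and tends to $-\infty$ as $\kappa\to-\infty$. Let $\kappa_0<0$ be its zero.

For $\kappa<\kappa_0$ and any integer $k\geq2$ we have $\ell_j\geq\ell_1>k^2\ell_1$. So none of the functions $\ell_j-k^2\ell_1$ vanishes identically. Likewise
\[
 \beta(\kappa)=\int_BA_0\,v_\kappa^2\,\exp\big(2i\sqrt{\ell_1(\kappa)}\log\tau_0\big)\,dy
\]
is analytic for $\kappa>\kappa_0$ and has a positive limit at $\kappa_0$. Avoiding a countable set, we can thus fix $\kappa>0$ such that, with $\mu=\sqrt{\ell_1(\kappa)}$,
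\begin{equation}\label{nonres}
 \beta\neq0,\qquad\hbox{and}\quad k^2\mu^2\hbox{ is not an eigenvalue for }k\in\Z\setminus\{\pm1\}.
\end{equation}

\emph{Step 2: Resonance in the ball} --- Let $R_\infty(\gamma)$ be defined as $R(\gamma)$, with $H$ replaced by the Dirichlet operator $H+\kappa A_0$. We extend it by zero on functions supported outside $B$. Set
\[
 W(\sigma,y)=2A_0(y)\cos\big(2\mu(\sigma+\log\tau_0(y))\big).
\]
Let $\Pi_\pm$ be the orthogonal projections on $e^{\pm i\mu\sigma}v_\kappa$, and let $P=\frac i{2\mu}(\Pi_+-\Pi_-)$. As $\varepsilon\downarrow0$,
\[
 \varepsilon R_\infty(\varepsilon\xi)\longrightarrow\xi^{-1}P\quad\hbox{in norm, locally uniformly for }\re\xi>0.
\]
Indeed this holds on each Fourier mode by (\ref{nonres}), and by (\ref{res}) the $k$-th mode has norm $O(1/|k|)$ uniformly in small $\varepsilon$.

In the basis $e^{\pm i\mu\sigma}v_\kappa$, the restriction of $PW$ to the range of $P$ has the matrix
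\[
 \frac i{2\mu}\begin{pmatrix}0&\beta\\-\overline\beta&0\end{pmatrix},
\]
with eigenvalues $\pm|\beta|/2\mu$. These are also eigenvalues of $WP$, so $\xi=|\beta|/2\mu$ is a singular point of $\xi^{-1}WP$. By stability we can fix $\varepsilon\in(0,\kappa/2)$ such that $\varepsilon WR_\infty(\gamma)$ has a singular point in $\{\re\gamma>0\}$. Note that large real $\gamma$ are not singular, by (\ref{res}).

\emph{Step 3: Building the wall} --- By Lemma~\ref{lem-beam}(ii) there are beams $(\tau_j,b_j)_{j\geq1}$ such that the functions $A_j=b_j^2|_\Hy$ vanish on $\overline B$ and the sets $\{A_j>0\}$ cover $\Hy\setminus\overline B$. Let
\[
 H_N=H+\kappa A_0+N\sum_{j=1}^NA_j\quad\hbox{on }L^2(\Hy),
\]
and define $R_N(\gamma)$ accordingly. The quadratic forms of the $H_N$ increase with $N$. They stay bounded exactly on the functions of $H^1(\Hy)$ which vanish a.e.\ outside $B$, that is on $H_0^1(B)$. By the monotone convergence theorem for closed forms \cite{simon}, the resolvents of $H_N$ converge strongly, off $[0,\infty)$, to the Dirichlet resolvent extended by zero. Hence $R_N(\gamma)\to R_\infty(\gamma)$ strongly, and likewise for the adjoints.

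If $(F_N)$ is bounded in $\mathcal L$, it follows that $(R_N-R_\infty)F_N$ tends weakly to $0$. It is also bounded in $H^1$, so its product with $W$ tends to $0$ in $\mathcal L$. Thus $WR_N(\gamma)\to WR_\infty(\gamma)$ in norm, locally uniformly by Vitali's theorem. By stability, for some $N$ and some $\gamma$ with $\re\gamma>0$, there is $F\neq0$ with $F+\varepsilon WR_N(\gamma)F=0$.

Now set
\[
 Q=\big(\kappa+2\varepsilon\cos(2\mu\log\tau_0)\big)\,b_0^2+N\sum_{j=1}^Nb_j^2.
\]
This potential is admissible, and $H+\widetilde Q=H_N+\varepsilon W$. So $v=R_N(\gamma)F\neq0$ satisfies $v=-R(\gamma)\widetilde Qv$, and $\widetilde Qv$ is a non-zero element of the kernel of $1+\widetilde QR(\gamma)$.\fin

\subsection{Back to the half-space}

\emph{Proof of Proposition \ref{prop-unst}} --- Take $\mu$, $Q$ and $\gamma$ from Lemma~\ref{lem-hyp} and set $\zeta=\Lambda^{-\gamma}$, so that $0<|\zeta|<1$.

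\emph{Step 1: $\zeta$ is singular in the case $+$} --- Assume the contrary. Let $\Phi\in C_c^\infty(\T\times\Hy)$, and set $F_0=\rho^{-3-\gamma}\Phi$ in $\mathcal C$ and $F_0=0$ elsewhere. Then $E^+F_0\in\PP_\zeta$, so $Lh=E^+F_0$ for some $h\in\PP_\zeta$. The function $F=F_0-Qh\in\ZZ_{\re\gamma}$ satisfies $F+QE^+F=F_0$. In $\mathcal C$, $\widetilde F=\rho^{3+\gamma}F$ is periodic in $\sigma$. Since $t\geq\rho$ there,
\[
 \|\widetilde F\|_{\mathcal L}^2\leq C\int_{1<\rho<\Lambda}|F|^2dX\leq C\int_1^\infty\|F(t)\|_2^2\,dt<\infty.
\]
The values of $E^+F$ in $\mathcal C$ depend only on $F|_{\mathcal C}$, and
\[
 e^\sigma(E^+F)(e^\sigma\cdot)=\int_\sigma^\infty\frac{\sin((\sigma'-\sigma)\sqrt H)}{\sqrt H}\,e^{3\sigma'}F(e^{\sigma'}\cdot)\,d\sigma'.
\]
Indeed, for a source in $C_c^\infty(\mathcal C)$, both sides solve the same wave equation on $\R\times\Hy$ and vanish for large $\sigma$. The identity extends to compactly supported $L^2$ sources by density, and then to $F$ by truncation and dominated convergence.

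It means that $\rho^{1+\gamma}E^+F=R(\gamma)\widetilde F$. Hence $(1+\widetilde QR(\gamma))\widetilde F=\Phi$, and $1+\widetilde QR(\gamma)$ has dense range. As $\widetilde QR(\gamma)$ is compact, this contradicts Lemma~\ref{lem-hyp}.

\emph{Step 2: $\zeta$ is singular in the case $-$} --- We indicate the case by a superscript. For $z\in\PP_\zeta^-$ and $h\in\PP_\zeta^+$, set $\langle z,h\rangle=\int_{1<t<\Lambda}Qzh\,dX$. This converges because $Q(t)\in L^{12/7}$. We claim that
\[
 \langle K^-z,h\rangle=\langle z,K^+h\rangle.
\]
The kernels of $E^\pm$ are positive and transposed to each other. So both sides are absolutely convergent integrals of the same measure on pairs $(X,X')$, which is invariant under $(X,X')\mapsto(\Lambda X,\Lambda X')$. They are taken over two fundamental domains of this map, namely $\{1\leq t<\Lambda\}$ and $\{1\leq t'<\Lambda\}$. The claim follows.

By Step 1 there is $h\neq0$ with $h=-E^+(Qh)$, and in particular $Qh\neq0$. Then $\langle\cdot,h\rangle$ is a non-zero linear form which vanishes on $L^-\PP_\zeta^-$. So $L^-$ is not invertible on $\PP_\zeta^-$.

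\emph{Step 3: Conclusion} --- Fix the case. Since $\widehat K(1)$ is compact, $1+\theta\widehat K(1)$ is invertible for all $\theta\neq1$ close to $1$. By stability, $\theta\widehat K$ still has a singular point in the open unit disc. We replace $Q$ by the admissible potential $\theta Q$, for such a real $\theta$. Then $L$ is invertible on $\PP_1$, and Lemma~\ref{lem-floq} applies for all small $\delta>0$.\fin

\section{Proof of the main theorems}\label{sec-main}

\subsection{A family of nonlinear solutions}

\begin{prop}\label{prop-fam}
In each of the cases $\pm$ there is a function $g$ of the form (\ref{g}) with the following property. Let $w\in\Y_{1/6}(I)$ be real, with $\square w\in\ZZ_{1/6}(I)$. Then, on an interval $I'$ of the form $[T,\infty)$ in the case $+$ and $(0,T)$ in the case $-$, the equation
\begin{equation}\label{YF}
 u=g+w-E(\square g+\square w+u^3)
\end{equation}
has a continuum of distinct real solutions $u\in\Y_0(I')$.
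\end{prop}
\emph{Proof} --- Take $Q$ and $\delta$ from Proposition~\ref{prop-unst}. By Lemma~\ref{lem-D}, for large $n$ the operator $1-D_n$ has the inverse $(1+D_n)(1-D_n^2)^{-1}$, on $\PP_1$ and on $\Y_\delta(I)$. Moreover $(L+D_n)z=z+3E(g_n^2z)$ and
\[
 (1-D_n)(L+D_n)=L-S_n,\qquad S_n:=D_nK+D_n^2\longrightarrow0\quad\hbox{in norm.}
\]
Below, the constants $C$ do not depend on $n$.

\emph{Step 1: A discretely self-similar solution} --- We look for a real $z\in\PP_1$ with
\begin{equation}\label{eqz}
 z+E\big(\square g_n+(g_n+z)^3\big)=0.
\end{equation}
Applying $1-D_n$ gives the equivalent equation
\[
 Lz=S_nz-(1-D_n)E\big(\square g_n+g_n^3+3g_nz^2+z^3\big).
\]
At $z=0$ the right hand side tends to $0$ as $n\to\infty$, by Lemma~\ref{lem-D}. By (\ref{tri}), its Lipschitz constant on the ball of radius $r\leq1$ is at most $o(1)+Cr$. Since $L$ is invertible on $\PP_1$, the contraction principle gives solutions $z_n$ for large $n$, and $z_n\to0$ in $\Y_0$. Set $\overline u_n=g_n+z_n$.

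\emph{Step 2: Using the kernel} --- Assume for the moment that $\epsilon:=\|w\|_{\Y_\delta(I)}+\|\square w\|_{\ZZ_\delta(I)}$ is small. By (\ref{eqz}), $u=\overline u_n+w+h$ solves (\ref{YF}) on $I$, with $g=g_n$, if and only if
\[
 h+E\big(\square w+(\overline u_n+w+h)^3-\overline u_n^3\big)=0.
\]
For $h\in\Y_\delta(I)$ this is equivalent to $Lh=\mathcal M(h)$, where
\[
 \mathcal M(h)=S_nh-(1-D_n)E\big(\square w+3\overline u_n^2w+3(\overline u_n^2-g_n^2)h+3\overline u_n(w+h)^2+(w+h)^3\big).
\]
By (\ref{tri}), $\|\mathcal M(0)\|_{\Y_\delta(I)}\leq C\epsilon$. On the ball of radius $r\leq1$, the Lipschitz constant of $\mathcal M$ is at most $\|S_n\|+C(\|z_n\|_{\Y_0}+r+\epsilon)$.

Let $M$ be a right inverse of $L$ and let $h_*\neq0$ be in its kernel. Fix $n$ large and $r$ small, independently of $w$. For $\epsilon$ and $|c|$ small enough, $c\in\R$, the map $h\mapsto ch_*+M\mathcal M(h)$ is a contraction of the ball. Its fixed point $h_c$ satisfies $Lh_c=\mathcal M(h_c)$. Since $ch_*=h_c-M\mathcal M(h_c)$, the map $c\mapsto h_c$ is injective.

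\emph{Step 3: General $w$} --- For $\dil^kw$, the quantity $\epsilon$ is $O(\Lambda^{-k/6})$ as $k\to+\infty$. We apply Step 2 to $\dil^kw$ with $k$ large, and then apply $\dil^{-k}$, which leaves $g$ unchanged.\fin

We shall need a truncation of $g$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $R\in\Lambda^\Z$, let $g^R$ be obtained by multiplying the $j$-th term of (\ref{g}) by $\chi(\tau_j/R)$. Then $g^R$ is smooth on $\{t\geq0\}$ and $g^R(X)=R^{-1}g^1(X/R)$. By Lemma~\ref{lem-beam}, $g-g^R$ is supported in $\{|t-|x||\leq CR\}$ and, uniformly in $R$,
\begin{equation}\label{gR}
 |g^R|\leq C|X|^{-1},\qquad|\square g^R|\leq C|X|^{-3},\qquad|\partial g^R|\leq C|X|^{-2}\ \hbox{ if }|x|\geq2t.
\end{equation}
For the last bound, note that $\tau_j$ is comparable to $|X|$ on $\operatorname{supp}b_j\cap\{|x|\geq2t\}$.

In the next two proofs $\varphi$ is an arbitrary free wave with Cauchy data in $C_c^\infty$. Such waves are dense in all the spaces considered.

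\subsection{Solutions with the same asymptotic state}

\emph{Proof of Theorem \ref{theoB}} --- We are in the case $+$. Let $w=\varphi+g^R-g$. For $t\geq1$ we have $|w|\leq C/t$ and $|\square w|\leq C/t^3$. By Huygens' principle, $w(t)$ is supported in a shell of volume $O(t^2)$. So $\|w(t)\|_6\leq Ct^{-2/3}$ and $\|\square w(t)\|_2\leq Ct^{-2}$. Proposition~\ref{prop-fam} gives a continuum of solutions on $[T,\infty)$ of
\[
 u=\varphi+g^R-E^+F,\qquad F=\square g^R+u^3,\qquad\|u(t)\|_6\leq Ct^{-1/2}.
\]
All of them solve (\ref{nlw}). For every $s\in(1/2,1]$,
\[
 \|E^+F(t)\|_{\dot H^s}\leq\int_t^\infty(t'-t)^{1-s}\|F(t')\|_2\,dt'\leq Ct^{1/2-s}.
\]
Hence $\|u(t)\|_q\leq Ct^{3/q-1}$ for $3<q\leq6$. By (\ref{sob}) and (\ref{gR}), the norms of $u^3(t)$ and $\square g^R(t)$ in $\dot H^{s-1}$ are therefore $O(t^{-1/2-s})$, which is integrable at infinity. It follows that $\Theta_tE^+F\to0$ in $\E^s$.

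By (\ref{sob}) and (\ref{gR}) again, $\Theta_tg^R\in\E^s$. By the integrability just proved, it has a limit $\psi^R$ in $\E^s$ as $t\to+\infty$. So for every solution in our family and every $s\in(1/2,1]$,
\[
 \Theta_tu\longrightarrow\psi:=\varphi+\psi^R\quad\hbox{in }\E^s.
\]
Since $[u]_T\in(\dot H^1\cap L^4)\times L^2$, each $u$ extends to a global finite energy solution. Finally $\|\psi^R\|_{\E^s}=R^{1/2-s}\|\psi^1\|_{\E^s}\to0$ as $R\to\infty$, so the states $\psi$ form a dense set.\fin

\subsection{Solutions with the same Cauchy data}

\emph{Proof of Theorem \ref{theoC}} --- We are in the case $-$. The data $[g]_0$ are well defined and smooth for $x\neq0$. They satisfy $|g|\leq C|x|^{-1}$ and $|\partial g|\leq C|x|^{-2}$, so they are locally integrable. Let $\phi$ be the free wave with these data. Write Duhamel's formula for the smooth function $g^R$ and let $R\to0$. By (\ref{gR}) and dominated convergence we obtain $g=\phi+E^-\square g$.

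For $R\in\Lambda^\Z$, let $\phi^R$ be the free wave with the compactly supported data $(1-\chi(|x|/R))[g]_0$. By (\ref{sob}), $\phi^R\in\E^s$ for $1/4\leq s<1/2$, and $\|\phi^R\|_{\E^s}=R^{1/2-s}\|\phi^1\|_{\E^s}\to0$ as $R\to0$. Hence the waves $\psi=\varphi+\phi^R$ are dense in $\E^s$.

The free wave $w=\psi-\phi$ has smooth data, with $w=O(|x|^{-1})$ and $\partial w=O(|x|^{-2})$ at infinity. So $w\in\E^{3/4}$ by (\ref{sob}). Thus $\|w(t)\|_4$ is bounded and $w\in\Y_{1/6}(I)$. Proposition~\ref{prop-fam} gives a continuum of solutions on $(0,T)$ of
\[
 u=\psi-E^-(u^3),\qquad\|u(t)\|_4\leq Ct^{-1/4}.
\]
It remains to check their continuity. Let $F_k$ be equal to $u^3$ for $2^{-k-1}T<t<2^{-k}T$ and to $0$ elsewhere. Its norm is $O(1)$ in $L^{4/3}_{t,x}$ and, by (\ref{sob}), $O(2^{-k/4})$ in $L^1_t\dot H^{-3/4}$. So $t\mapsto\Theta_tE^-F_k$ is continuous and $O(1)$ in $\E^{1/2}$ by (\ref{strich}), and continuous and $O(2^{-k/4})$ in $\E^{1/4}$. It vanishes at $t=0$. By interpolation it is $O(2^{-k(1/2-s)})$ in $C^0([0,T],\E^s)$. Summing over $k\geq0$ concludes the proof.\fin

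\section{Examples}\label{sec-ex}

For $\lambda>0$, the substitution $u\mapsto\sqrt\lambda\,u$ reduces the equation in Theorem~\ref{theoA}(ii) to (\ref{nlw}). Also (\ref{duh}) can always be solved in $L^4$ near $t_2$, whether $t_2$ is finite or not. So the hypothesis of (ii) follows from any global $L^4$ bound valid on a class of data stable under scalar multiplication.\\

\noindent\textbf{The Klein--Gordon equation}\\
If $m>0$, all finite energy solutions are global and scatter in $\E^1$ \cite{brenner}, so they belong to $L^4(\R^{1+3})$. Hence (\ref{ML}) holds for all $\psi\in\E^1$ and all $J$. For $J=\R$ it expresses $f(u_-)$ in terms of $u_+$, whatever the energy.\\

\noindent\textbf{The wave equation}\\
If $m=0$, (\ref{ML}) holds for all $\psi\in\E^{1/2}\cap\E^1$ and all bounded $J$, by conservation of energy. It holds for all $J$ and all radial $\psi\in\E^{1/2}$, since B.~Dodson \cite{dodson} proved that radial $\dot H^{1/2}\times\dot H^{-1/2}$ data give global solutions in $L^4(\R^{1+3})$. For large non-radial data in $\E^{1/2}$ our statement remains conditional on this bound.\\

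\noindent\textbf{A divergent chronological exponential}\\
The resummation in (\ref{ML}) cannot be omitted. Take $J=(-1,0)$ and data $[\psi]_0\in C_c^\infty$ equal to $(A,0)$ on $\{|x|\leq3\}$, with $A>0$. Let $f(\varphi)$ be a smooth average of $\varphi(-1,\cdot)$ over the unit ball. By finite speed of propagation, $\sum_k\lambda^k(U^{[k]}f)(\psi)$ is the Taylor series of $y_\lambda(1)$, where
\[
 y_\lambda''+m^2y_\lambda+\lambda y_\lambda^3=0,\qquad y_\lambda(0)=A,\quad y_\lambda'(0)=0.
\]
If $A$ is large, $y_{-1/2}$ blows up before time $1$. So $y_\lambda(1)$ becomes unbounded as $\lambda$ decreases from $0$ to some $\lambda_*\geq-1/2$. The radius of convergence is then at most $1/2$, and (\ref{texp}) diverges at $\psi$.

\begin{thebibliography}{99}
\bibitem{abc} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).
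\bibitem{bz} J. Baez, Z. Zhou, \emph{Analyticity of scattering for the $\phi^4$ theory}, Comm. Math. Phys. 124 (1989).
\bibitem{brenner} P. Brenner, \emph{On scattering and everywhere defined scattering operators for nonlinear Klein--Gordon equations}, J. Differential Equations 56 (1985).
\bibitem{burnett} G. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989).
\bibitem{cg} R. Carles, I. Gallagher, \emph{Analyticity of the scattering operator for semilinear dispersive equations}, Comm. Math. Phys. 286 (2009), arXiv:0801.3774.
\bibitem{cct} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.
\bibitem{cpr} F. Colombini, V. Petkov, J. Rauch, \emph{Exponential growth for the wave equation with compact time-periodic positive potential}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{dodson} B. Dodson, \emph{Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation}, Duke Math. J. 170 (2021).
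\bibitem{gv} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Klein--Gordon equation}, Math. Z. 189 (1985); II, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).
\bibitem{hardy} G.H. Hardy, \emph{Divergent series}, Oxford, 1949.
\bibitem{helein} F. H\'elein, \emph{First integrals for nonlinear dispersive equations}, arXiv preprint, November 2013.
\bibitem{js} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).
\bibitem{kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{ls} H. Lindblad, C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).
\bibitem{pecher} H. Pecher, \emph{Self-similar and asymptotically self-similar solutions of nonlinear wave equations}, Math. Ann. 316 (2000).
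\bibitem{qz} P. Qu, M. Zhang, \emph{Sharp non-uniqueness of weak solutions to the semilinear wave equation}, arXiv:2609.15442.
\bibitem{shen} R. Shen, \emph{Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory}, arXiv:1808.08656.
\bibitem{simon} B. Simon, \emph{A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal. 28 (1978).
\bibitem{str70} R. Strichartz, \emph{Convolutions with kernels having singularities on a sphere}, Trans. Amer. Math. Soc. 148 (1970).
\bibitem{str77} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).
\bibitem{vishik} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, I and II, arXiv preprints, 2018.
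\end{thebibliography}

\end{document}
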